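\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\lra}{\longrightarrow}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rk}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Balanced curves on Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

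\begin{abstract}
A rational curve with balanced normal bundle moves through as many general points as a dimension count allows. We prove that a general Fano complete intersection of dimension at least $3$ contains such curves in every degree, and we determine the degrees in which the restricted tangent bundle can be balanced. We also treat curves of arbitrary genus and large degree.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The deformations of an immersion $f:\PP^1\to X$ into a smooth variety are governed by the normal bundle $N_f$ and the restricted tangent bundle $f^*T_X$. Each is a direct sum of line bundles, and is called balanced if the degrees of the summands differ by at most $1$. When $N_f$ is balanced, the curve can be moved through the expected number of general points of $X$. When $f^*T_X$ is balanced, the same is true with the preimages of the points prescribed. The existence of such curves is the interpolation problem for $X$.

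For projective space the problem was solved in genus $0$ by Sacchiero \cite{sa} and in arbitrary genus in \cite{aly,lv}. For Grassmannians there are obstructions in infinitely many degrees. The survey \cite{clv} describes these results and gives further references.

For a general Fano complete intersection $X\subset\PP^n$ the answer has been known only in part. Coskun and Riedl \cite{cr} found rational curves with balanced normal bundle in degrees up to about $n$, and Shen \cite{sh} treated very free curves on threefolds. For hypersurfaces, Ran \cite{r1,r2} reached all large degrees when the index is $1$; for higher index his curves have degrees subject to arithmetical conditions. Mioranci \cite{mi} settled the case of the restricted tangent bundle for rational curves on hypersurfaces, and Coskun, Larson and Vogt \cite[Section 3]{clv} ask for the analogue for complete intersections. Our object here is to solve the problem in genus $0$, for both bundles and in all degrees, and to remove the arithmetical conditions in higher genus.

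We keep $X$ fixed and raise the degree by attaching one line at a time. Degenerations of this kind go back to \cite{hh} and are used in \cite{aly,cr,lv}. The difficulty on a complete intersection is that the line cannot be attached in a general direction. We show that attaching a line amounts to imposing a double point on a linear system on the variety of lines meeting the curve. If the double point imposes too few conditions, then some member of the system is singular along a curve, and a count of degrees rules this out.

Section \ref{pre} reviews what we need and what is known, and the results are stated in section \ref{state}. Section \ref{nec} contains the necessary conditions. In section \ref{lines} we study the lines meeting a curve, and in section \ref{attach} we carry out the inductive step. Theorems \ref{t1} and \ref{t2} are proved in section \ref{zero} and Theorem \ref{t3} in section \ref{higher}.

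We work over $\CC$. The letter $C$ denotes a smooth irreducible projective curve of genus $g$ with canonical bundle $K$. The slope of a bundle $E$ on $C$ is $\mu(E)$, and $E^r$ is the direct sum of $r$ copies of $E$. An immersion is an unramified morphism. We write $x_+:=\max\{x,0\}$.

\section{Review of known results}\label{pre}

\subsection{Definitions}
Throughout, $X\subset\PP^n$ is a smooth complete intersection of $c\ge1$ hypersurfaces of degrees $d_1,\dots,d_c\ge2$. We assume that its dimension $m=n-c$ is at least $3$ and that its index $i=n+1-\sum d_s$ is positive. Then
\begin{equation}\label{eq21}
\sum_{s=1}^c(d_s-1)=m+1-i.
\end{equation}
Thus $i\le m$, with equality only for quadrics, and $i=m-1$ only for cubics and intersections of two quadrics. If $f:C\to X$ has degree $e=\deg f^*\cO(1)$, then $f^*T_X$ has degree $ei$. If $f$ is an immersion, then $N_f$ has rank $m-1$ and degree $ei+2g-2$.

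For a vector bundle $E$ of rank $r$ on $C$, put
\[h_E(k):=\min\{h^0(E^*\otimes M)\mid M\in\Pic^kC\},\qquad \rho_E(k):=h_E(k)-h_E(k-1).\]
For general $(M,t)\in\Pic^kC\times C$, the evaluation map of $H^0(E^*\otimes M)$ at $t$ has rank $\rho_E(k)$. It follows that $\rho_E$ is non-decreasing, from $0$ for $k\ll0$ to $r$ for $k\gg0$. So there are unique integers $a_1\le\dots\le a_r$, the \emph{type} of $E$, such that
\begin{equation}\label{eq22}
h_E(k)=\sum_j(k+1-a_j)_+,\qquad \rho_E(k)=\#\{j\mid a_j\le k\}.
\end{equation}
By Riemann--Roch,
\begin{equation}\label{eq23}
\sum_j a_j=\deg E+rg.
\end{equation}
On $\PP^1$ the type is the splitting type. We call $E$ \emph{balanced} if $a_r-a_1\le1$. Equivalently, $h^0(E\otimes M)\,h^1(E\otimes M)=0$ for a general line bundle $M$ of each degree. This is an open condition. When $\chi(E)\ge rg$, it implies that $E$ is balanced in the sense of \cite{r2}, where one twists down by general effective divisors.

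For a non-decreasing sequence $\mathbf a=(a_1,\dots,a_r)$, let $h_{\mathbf a}(k)$ be the sum in \eqref{eq22} and put
\[u(\mathbf a):=\sum_j(a_r-1-a_j)_+=h_{\mathbf a}(a_r-2).\]
We write $u(E)$ for $u(\mathbf a)$ when $E$ has type $\mathbf a$. So $E$ is balanced if and only if $u(E)=0$.

\begin{lem}\label{l21}
\begin{itemize}
\item[(i)] If $\mathbf a$ and $\mathbf b$ have the same length and the same sum, and $h_{\mathbf a}\le h_{\mathbf b}$, then $u(\mathbf a)\le u(\mathbf b)$.
\item[(ii)] Adding $1$ to each of $a_1,\dots,a_\sigma$ (where $0\le\sigma\le r$) and reordering does not increase $u$. If $\sigma=1$ and $u(\mathbf a)>0$, it decreases $u$ by $1$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Since the sums agree, $\sum(a_j-k-1)_+\le\sum(b_j-k-1)_+$ for all $k$. Taking $k=b_r-1$ gives $a_r\le b_r$. Hence $u(\mathbf a)\le h_{\mathbf b}(a_r-2)\le u(\mathbf b)$.

(ii) If the maximum is unchanged, both assertions are clear. Otherwise every entry below the old maximum increases by $1$, as does the maximum, so $u$ is unchanged. For $\sigma=1$ the latter case occurs only if $u(\mathbf a)=0$.
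\end{proof}

\subsection{Deformations of curves}
Let $\delta\ge1$. A morphism $f:C\to X$ is \emph{$\delta$-free} if $H^1(f^*T_X(-D))=0$ for every effective divisor $D$ of degree $\delta$. This is an open condition. It implies that $f$ is $1$-free, in which case we say that $f$ is \emph{free}.

\begin{prop}\label{p22}\cite[II.1.7, II.1.8, II.3.5, II.3.11]{ko}
\begin{itemize}
\item[(i)] The free morphisms form a smooth open subscheme $H$ of $\Hom(C,X)$, and the evaluation map $C\times H\to X$ is smooth.
\item[(ii)] A general deformation of a $2$-free morphism is an embedding.
\item[(iii)] Let $\cC\to B$ be a flat projective family of nodal curves with fibre $Y$ over $0\in B$. A morphism $F_0:Y\to X$ with $H^1(F_0^*T_X)=0$ extends to $\cC$ after $B$ is replaced by an \'etale neighbourhood of $0$.
\item[(iv)] There is a dense open set $X^\circ\subset X$ such that every line or smooth conic of $X$ which meets $X^\circ$ is free.
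\end{itemize}
\end{prop}

The next statement is local at the node, so it holds for immersions as well as for embeddings.

\begin{prop}\label{p23}\cite[Corollary 3.2]{hh}
Let $Y=Y_1\cup Y_2$ be a curve with smooth components meeting in one node $p$, immersed in a smooth variety $W$. Then $N_{Y/W}|_{Y_1}$ is the sheaf of sections of $N_{Y_1/W}$ having at most a simple pole at $p$, in the direction of $T_pY_2$.
\end{prop}

\subsection{Lines and conics}
For a line $l\subset X$, the bundle $N_{l/X}$ has degree $i-2$ and is a subbundle of $\cO(1)^{n-1}$. Hence a free line has
\begin{equation}\label{eq24}
N_{l/X}\cong\cO(1)^{i-2}\oplus\cO^{m+1-i}.
\end{equation}
If $H^1(N_{l/X})=0$, the scheme of lines of $X$ is smooth of dimension $m+i-3$ at $l$. The only generality that we require of $X$ is the following condition.

\medskip
\noindent(L)\quad \emph{The union of the lines $l\subset X$ with $H^1(N_{l/X})\ne0$ has codimension at least $2$ in $X$.}
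\medskip

\begin{lem}\label{l24}
Condition {\rm(L)} holds for a general complete intersection of any type. It holds for every smooth $X$ with $i\ge m-1$.
\end{lem}
\begin{proof}
In both cases $H^1(N_{l/X})=0$ for all $l$. The equations of a general $X$ give a general section of a globally generated bundle on the Grassmannian of lines, so this section vanishes transversally. Transversality at $l$ means that $H^0(N_{l/\PP^n})\to\bigoplus H^0(\cO_l(d_s))$ is surjective, that is, $H^1(N_{l/X})=0$. If $i\ge m-1$, then $N_{l/X}$ has $m-1$ summands of degree $\le1$ and total degree $\ge m-3$, so each has degree $\ge-1$.
\end{proof}

The following lemma is well known. We give a proof for convenience.

\begin{lem}\label{l25}
If $i\ge2$, then $X$ contains a free line. If $i=1$, then $X$ contains a smooth conic with trivial normal bundle.
\end{lem}
\begin{proof}
The lines through $p\in X$ are defined in $\PP(T_pX)=\PP^{m-1}$ by $m+1-i$ equations, so they exist when $i\ge2$. Now take $p\in X^\circ$.

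Suppose that $i=1$, so that $\sum d_s=n$. Let $Q\subset\PP^n$ be a smooth conic, which we identify with $\PP^1$ with affine coordinate $x$. Write $N_{Q/\PP^n}=\cO(4)\oplus\cO(2)^{n-2}$ as the direct sum of the $c$ pieces $\cO(4)\oplus\cO(2)^{d_1-2}$ and $\cO(2)^{d_s}$ for $s\ge2$. Map the first piece to $\cO(2d_1)$ by $(1,x^4,x^6,\dots,x^{2d_1-2})$ and the others to $\cO(2d_s)$ by $(1,x^2,\dots,x^{2d_s-2})$. The resulting map $\theta:N_{Q/\PP^n}\to\bigoplus\cO(2d_s)$ is bijective on global sections after twisting by $\cO(-1)$. So $\theta$ is surjective and its kernel is a trivial bundle.

Since $Q$ is projectively normal and is the complete intersection of a quadric and hyperplanes, $\theta$ is induced by forms of degrees $d_1,\dots,d_c$ vanishing on $Q$. Their zero scheme is smooth along $Q$, and $Q$ has trivial normal bundle in it. Therefore $Q$ deforms with the equations and with a marked point. By properness of the Hilbert scheme of conics, every point of every complete intersection of this type lies on a possibly degenerate conic. No line of $X$ is free, so a conic through a point of $X^\circ$ is smooth and free. Its normal bundle has degree $0$ and is therefore trivial.
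\end{proof}

\subsection{Known cases}
We record the closest earlier results for comparison. They are not used in the proofs. In each of them $X$ is general.

\begin{theorem}\label{t26}\cite{cr}
If some $d_s\ge3$, then $X$ contains rational curves with balanced normal bundle of every degree $e\le n$. If all $d_s=2$ and $n\ge2c+1$, the same holds for $e\le n-1$.
\end{theorem}

A few further degrees are also covered in \cite{cr}.

\begin{theorem}\label{t27}\cite{r1,r2}
Let $X$ be a hypersurface of degree $d$. If $d=n$, then $X$ contains curves of genus $g$ and degree $e$ with balanced normal bundle for $g=0$, $e\ge n-1$ and for $g\ge1$, $e\ge4g(n-1)$. If $d<n$, it contains such curves when $(n,d,g,e)$ satisfies certain arithmetical conditions.
\end{theorem}

By Chang's appendix to \cite{r2}, these conditions hold for $e$ in at least one arithmetic progression with difference $d(n-2)$. There are similar results in \cite{r2} for the restricted tangent bundle.

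\begin{theorem}\label{t28}\cite{mi}
A hypersurface $X$ of degree $d\ge3$ contains rational curves of degree $e$ with balanced restricted tangent bundle whenever $ei>m$. On a quadric such curves exist for even $e$, but not for odd $e$.
\end{theorem}

\section{Statement of results}\label{state}

We assume from now on that $X$ satisfies (L). By Lemma \ref{l24}, the results apply to a general Fano complete intersection of dimension at least $3$, and also to every smooth quadric, cubic or intersection of two quadrics of dimension at least $3$. For the normal bundle in genus $0$ there are no exceptions.

\begin{theorem}\label{t1}
For every $e\ge1$ there is an immersion $f:\PP^1\to X$ of degree $e$ such that $N_f$ is balanced. If $(i,e)\ne(1,3)$, then $f$ can be taken to be an embedding.
\end{theorem}

The second theorem answers the question of \cite{clv} for complete intersections in projective space. Quadrics must be excluded, by Theorem \ref{t28}.

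\begin{theorem}\label{t2}
Suppose that $X$ is not a quadric and let $e\ge1$. There is a morphism $f:\PP^1\to X$ of degree $e$ such that $f^*T_X$ is balanced if and only if $ei\ge m+1$.
\end{theorem}

Together these solve the interpolation problem for rational curves.

\begin{cor}\label{c1}
Let $e,q\ge1$.
\begin{itemize}
\item[(a)] There is an irreducible rational curve of degree $e$ in $X$ through $q$ general points if and only if $ei-2\ge(m-1)(q-1)$.
\item[(b)] Suppose that $X$ is not a quadric and that $q\ge3$. Fix distinct points $t_1,\dots,t_q\in\PP^1$. For general $x_1,\dots,x_q\in X$, there is a morphism $f:\PP^1\to X$ of degree $e$ with $f(t_j)=x_j$ for all $j$ if and only if $ei\ge m(q-1)$.
\end{itemize}
\end{cor}

In higher genus we obtain all large degrees, and the curve can be chosen in advance.

\begin{theorem}\label{t3}
Let $C$ be any curve of genus $g\ge1$. The following hold for all sufficiently large $e$.
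\begin{itemize}
\item[(a)] Suppose that $i\ne m-1$ or that $m-1$ does not divide $2g-2$. Then there is an embedding $f:C\to X$ of degree $e$ such that $N_f$ is balanced.
\item[(b)] Suppose that $X$ is not a quadric. Then there is an embedding $f:C\to X$ of degree $e$ such that $f^*T_X$ is balanced.
\end{itemize}
\end{theorem}

\begin{rem}\label{r1}
We do not know whether the hypothesis in Theorem \ref{t3}(a) is needed; it is a restriction only for cubics and intersections of two quadrics. Condition (L) cannot simply be dropped from Theorem \ref{t1}, since every line on the Fermat quartic threefold has normal bundle $\cO(1)\oplus\cO(-2)$ (see \cite{te}). We do not know whether it is needed for $e\ge2$.
\end{rem}

\section{Necessary conditions}\label{nec}

\begin{prop}\label{p41}
The inequalities in Theorem \ref{t2} and Corollary \ref{c1} are necessary.
\end{prop}
\begin{proof}
The differential of a non-constant $f:\PP^1\to X$ is a non-zero map $\cO(2)\to f^*T_X$. So, if $f^*T_X$ is balanced, all its summands have degree $\ge1$ and one has degree $\ge2$. This gives $ei\ge m+1$.

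For Corollary \ref{c1}(b), generic smoothness gives a morphism $f$ for which $H^0(f^*T_X)$ maps onto the sum of the fibres at $t_1,\dots,t_q$. Every summand of $f^*T_X$ then has degree $\ge q-1$. For (a) we allow the $t_j$ to move, and reach the same conclusion for the quotient of $f^*T_X$ by the saturation of $T_{\PP^1}$. This quotient has rank $m-1$ and degree $\le ei-2$.
\end{proof}

\section{The lines meeting a curve}\label{lines}

Let $f:C\to X$ have degree $e>0$. Let $\pi:P\to C$ be the bundle of one-dimensional subspaces of $f^*T_X$, with tautological bundle $\cO_P(-1)$. For a line bundle $M$ on $C$, put $\cL_M:=\cO_P(1)\otimes\pi^*M$, so that
\[H^0(P,\cL_M)=H^0(C,f^*\Omega_X\otimes M).\]
Let $U\to X$ be the universal line over the scheme of lines of $X$ and put
\[Z:=C\times_XU=\{(t,l)\mid f(t)\in l\subset X\}.\]
We regard $Z$ as a subscheme of $P$ by sending $(t,l)$ to the tangent direction of $l$ at $f(t)$. For general $f(t)$, the fibre $Z_t\subset P_t$ is the variety of minimal rational tangents of Hwang and Mok when $i\ge2$ (see \cite{hw}).

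\begin{lem}\label{l51}
$Z$ is the zero scheme of a section of a vector bundle $G$ of rank $m+1-i$ on $P$, which has a filtration with quotients
\[\cO_P(j)\otimes\pi^*f^*\cO(d_s),\qquad 1\le s\le c,\quad 2\le j\le d_s.\]
\end{lem}
\begin{proof}
A point of $P_t$ is a line $l\subset\PP^n$ tangent to $X$ at $p=f(t)$. The $s$-th equation of $X$ restricts to an element of $H^0(\cO_l(d_s)(-2p))$. The sum of these spaces is the fibre of $G$, and the restrictions define the section. Filter by the order $j$ of vanishing at $p$. The leading coefficient lies in $\cO(d_s)_p\otimes(T_p^*l)^{\otimes j}$, and the rank is given by \eqref{eq21}.
\end{proof}

We call $f$ \emph{good} if it is free, $f(C)$ meets $X^\circ$, every line $l\subset X$ meeting $f(C)$ has $H^1(N_{l/X})=0$, and $Z$ is smooth of pure dimension $i-1$ (or empty). In this case $N_{Z/P}=G|_Z$.

\begin{lem}\label{l52}
A general deformation of a non-constant free morphism is good.
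\end{lem}
\begin{proof}
The evaluation map $C\times H\to X$ is smooth. So a general member of $H$ meets $X^\circ$ and misses any given closed set of codimension $\ge2$, in particular the closure of the set in (L). The part $U'$ of $U$ lying over the lines with $H^1(N_{l/X})=0$ is smooth of dimension $m+i-2$. Hence $(C\times H)\times_XU'$ is smooth of dimension $\dim H+i-1$. Now apply generic smoothness to its projection to $H$.
\end{proof}

For $i\ge2$ we need to know how many conditions a double point of $Z$ imposes on sections of $\cL_M$. The next lemma is a form of the classical argument which shows that the dual of a smooth complete intersection is a hypersurface (compare \cite{ein}).

\begin{lem}\label{l53}
Let $Z'$ be a smooth irreducible closed subvariety of a smooth projective variety $P'$. Let $\cL$ be a line bundle on $P'$ and $L\subset H^0(\cL)$ a subspace whose base locus does not contain $Z'$. Suppose that
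\begin{itemize}
\item[(a)] there is an open set $P^\circ\subset P'$ meeting $Z'$ such that no non-zero element of $L$ vanishes to order $2$ at a point of $P^\circ$;
\item[(b)] $H^0(\nu^*(N^*_{Z'/P'}\otimes\cL))=0$ whenever $\nu:\Gamma\to Z'$ is the normalisation of an irreducible closed curve not contained in the base locus of $L$.
\end{itemize}
Then, for general $z\in Z'$, the map $L\to\cL\otimes\cO_{Z'}/\fm_z^2$ has rank $\min\{\dim L,\dim Z'+1\}$.
\end{lem}
\begin{proof}
Let $Z^\circ$ be the complement of the base locus in $Z'\cap P^\circ$. Let $\psi$ be the morphism from $Z^\circ$ to projective space defined by $L$, and $V$ the closure of its image. By generic smoothness, the rank in question is $\dim V+1$. If this is smaller than asserted, then $V$ is a proper subvariety of the projective space and the fibres of $\psi$ have positive dimension.

Choose a smooth point $y$ of $V$ in the image of $\psi$, and a non-zero $\phi\in L$ whose hyperplane is tangent to $V$ at $y$. Then $\phi|_{Z'}$ vanishes to order $2$ along $\psi^{-1}(y)$. Let $\nu:\Gamma\to Z'$ normalise the closure of a curve in $\psi^{-1}(y)$. Since $\phi$ vanishes on this curve, $d\phi$ is a well-defined section of $\nu^*(\Omega_{P'}\otimes\cL)$. Its image in $\nu^*(\Omega_{Z'}\otimes\cL)$ is zero, so it is a section of $\nu^*(N^*_{Z'/P'}\otimes\cL)$. It is non-zero by (a), which contradicts (b).
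\end{proof}

\begin{prop}\label{p54}
Suppose that $i\ge2$ and that $f$ is good.
\begin{itemize}
\item[(i)] Let $f(t)\in X^\circ$. Then $Z_t$ is smooth of dimension $i-2$ and spans $P_t$, and $Z\to C$ is smooth along $Z_t$. Let $L$ be a space of linear forms on $P_t$, and $Z'$ a component of $Z_t$ not contained in its base locus. For general $z\in Z'$, the map $L\to\cO_{Z_t}(1)\otimes\cO_{Z_t}/\fm_z^2$ has rank $\min\{\dim L,i-1\}$.
\item[(ii)] Let $M$ have degree $k<e$, and let $L\subset H^0(f^*\Omega_X\otimes M)$ be a subspace which injects into the fibre at a general point of $C$. Let $Z'$ be a component of $Z$ which dominates $C$ and is not contained in the base locus of $L$. For general $z\in Z'$, the map $L\to\cL_M\otimes\cO_Z/\fm_z^2$ has rank $\min\{\dim L,i\}$.
\end{itemize}
\end{prop}
\begin{proof}
(i) The smoothness assertions hold because all lines through $f(t)$ are free. So $Z_t$ is a non-empty reduced complete intersection in $P_t$ of hypersurfaces of degrees $j\ge2$, and therefore lies in no hyperplane. The bundle $N^*_{Z_t/P_t}(1)$ is a sum of bundles $\cO(1-j)$, so Lemma \ref{l53} applies.

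(ii) We check the hypotheses of Lemma \ref{l53}. For (a), take the part of $P$ over the points where $L$ injects into the fibre. For (b), put $x=\deg\nu^*\cO_P(1)$, and let $\gamma\ge0$ be the degree of $\Gamma\to C$. Some section of $\cL_M$ is non-zero on $\Gamma$, so
\begin{equation}\label{eq51}
x+k\gamma\ge0.
\end{equation}
By Lemma \ref{l51}, $\nu^*(N^*_{Z/P}\otimes\cL_M)$ is filtered by line bundles of degrees
\[(1-j)x+(k-d_se)\gamma,\qquad 2\le j\le d_s.\]
If $\gamma=0$, then $x>0$ and these degrees are negative. If $\gamma>0$, then by \eqref{eq51} they are at most $(jk-d_se)\gamma$, which is negative because $k<e$ and $j\le d_s$.
\end{proof}

When $i=1$ the scheme $Z$ is finite, and a different argument leads to the same bound on $\deg M$.

\begin{prop}\label{p55}
Suppose that $i=1$, that $f$ is good and that $\deg M<e$. Then no non-zero section of $\cL_M$ vanishes identically on $Z$.
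\end{prop}
\begin{proof}
Here $G$ has rank $m=\dim P$, and the Koszul complex of its section resolves the ideal sheaf of $Z$. So it is sufficient to prove that
\[H^{q-1}\big(P,\textstyle\bigwedge^qG^*\otimes\cL_M\big)=0\quad\mbox{for }1\le q\le m.\]
By Lemma \ref{l51}, $\bigwedge^qG^*\otimes\cL_M$ is filtered by line bundles of negative degree on the fibres $\PP^{m-1}$ of $\pi$. Its only possible non-zero direct image is thus $R^{m-1}\pi_*$. This settles the cases $q<m$, and for $q=m$ we must show that $R^{m-1}\pi_*(\det G^*\otimes\cL_M)$ has no sections.

Put $\Delta=\sum d_s(d_s-1)$. The sum of $j-1$ over the $m$ pairs $(s,j)$ is $\Delta/2$, so
\[\det G=\cO_P(m+\Delta/2)\otimes\pi^*f^*\cO(\Delta).\]
Relative duality gives $R^{m-1}\pi_*\cO_P(-m-b)=f^*(\Sym^bT_X\otimes\det T_X)$ for $b\ge0$, and $\det T_X=\cO(1)$. Taking $b=\Delta/2-1$, we obtain
\[R^{m-1}\pi_*(\det G^*\otimes\cL_M)=f^*\Sym^b(T_X(-2))\otimes M\otimes f^*\cO(-1).\]
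Now $\Omega_X(2)$ is globally generated, so $\Sym^b(T_X(-2))$ is a subbundle of a trivial bundle. Since $M\otimes f^*\cO(-1)$ has negative degree, there are no sections.
\end{proof}

\section{Attaching a line}\label{attach}

We treat two cases together. In the \emph{normal case}, $f$ is an immersion, $E=N_f$ and $W=X$. In the \emph{tangent case}, $E=f^*T_X$, $W=C\times X$, and $C$ is embedded in $W$ as the graph of $f$. In both cases $E=N_{C/W}$ and $E^*$ is a subbundle of $f^*\Omega_X$. We write $r=\rk E$ and note that $i-1\le m-1\le r$.

Let $f$ be good and $z=(t_0,l)\in Z$, and put $p=f(t_0)$. If $i\ge2$ and $p\in X^\circ$, let $\widehat T_z\subset T_pX$ be the affine tangent space to $Z_{t_0}$ at $z$; it has dimension $i-1$. We call $z$ \emph{admissible} if either $i=1$, or $i\ge2$, $p\in X^\circ$ and $\widehat T_z$ injects into the fibre $E_{t_0}$. Let $Y=C\cup l$ be the nodal curve obtained by identifying $t_0$ with $p$. We map $Y$ to $W$, sending $l$ to $\{t_0\}\times l$ in the tangent case.

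\begin{lem}\label{l61}
If $z$ is admissible, then $Y\to W$ is an immersion and
\[N_{Y/W}|_l\cong\cO(1)^{i-1}\oplus\cO^{r+1-i}.\]
If $i=1$, then moreover $N_{l/X}\cong\cO^{m-2}\oplus\cO(-1)$.
\end{lem}
\begin{proof}
The bundle $N_{l/W}$ is $N_{l/X}$ in the normal case and $N_{l/X}\oplus\cO$ in the tangent case. Let $w$ be the image in its fibre at $p$ of a non-zero tangent vector to $C$.

Suppose that $i\ge2$. By \eqref{eq24}, $N_{l/W}\cong\cO(1)^{i-2}\oplus\cO^{r+2-i}$. The tangent space to $Z_{t_0}$ at $z$ is $H^0(N_{l/X}(-p))$, so the fibre of $\cO(1)^{i-2}$ at $p$ is $\widehat T_z/T_pl$. The vector $w$ does not lie in this fibre. In the normal case this is admissibility, and in the tangent case $w$ has a non-zero component in the extra summand $\cO$. So $w$ spans the fibre of a direct summand $\cO$, which Proposition \ref{p23} replaces by $\cO(1)$.

Suppose that $i=1$. Since $Z$ is reduced and finite and $\dim U=m-1$ at $(p,l)$, the images of $T_{t_0}C$ and of the tangent space to $U$ are complementary in $T_pX$. Hence $H^0(N_{l/X})$ maps isomorphically onto a hyperplane in the fibre of $N_{l/X}$ at $p$, and this hyperplane does not contain the image of $T_{t_0}C$. As $H^1(N_{l/X})=0$, we get $N_{l/X}\cong\cO^{m-2}\oplus\cO(-1)$. In both cases $w$ spans the fibre of a direct summand $\cO(-1)$ of $N_{l/W}$, which Proposition \ref{p23} replaces by $\cO$.
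\end{proof}

For a line bundle $M$ on $C$, consider the restriction map
\[J_{M,z}:H^0(E^*\otimes M)\lra\cL_M\otimes\cO_Z/\fm_z^2,\]
whose target has dimension $i$.

\begin{prop}\label{p62}
Let $f$ be good and $\delta$-free of degree $e$, and let $z$ be admissible. Then there is a $\delta$-free morphism $f^+:C\to X$ of degree $e+1$, which is an immersion in the normal case, such that the corresponding bundle $E^+$ satisfies
\[h_{E^+}(k)\le\dim\ker J_{M,z}\]
for all $k$ and all $M\in\Pic^kC$.
\end{prop}
\begin{proof}
Let $B$ be a smooth curve with a point $0$, and let $\cC$ be the blow-up of $C\times B$ at $(t_0,0)$. We identify the fibre over $0$ with $Y$; the other fibres are copies of $C$. The map $F_0:Y\to X$ has $H^1(F_0^*T_X)=0$, because $H^1(f^*T_X(-t_0))=0$ and $H^1(T_X|_l)=0$. By Proposition \ref{p22}(iii), we can suppose that $F_0$ extends to $\cC$. This gives morphisms $f_\beta:C\to X$ of degree $e+1$ for $\beta\ne0$. By Lemma \ref{l61}, after shrinking $B$, the induced map $\cC\to W\times B$ is an immersion. Its normal bundle $\cN$ restricts to $N_{Y/W}$ on $Y$, and on the other fibres to the bundle $E_\beta$ corresponding to $f_\beta$.

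Let $\tau$ be a local coordinate at $t_0$ and put $E_1:=N_{Y/W}|_C\supset E$. Let $\Lambda$ be the fibre at the node of the summand $\cO(1)^{i-1}$ of Lemma \ref{l61}. We regard $\Lambda$ as a subspace of the fibre of $E_1$ at $t_0$ and define
\[\widetilde E:=\{\sigma\in E_1(t_0)\mid(\tau\sigma)(t_0)\in\Lambda\}\supset E_1.\]
For a line bundle $A$ on $C$, pulled back to $\cC$, consider $\cN\otimes\cO_\cC(l)\otimes A$. Its restriction to $C$ is $E_1(t_0)\otimes A$. Its restriction to $l$ is $\cO^{i-1}\oplus\cO(-1)^{r+1-i}$, which has no $H^1$ and whose sections map isomorphically onto $\Lambda$. So its cohomology on $Y$ is that of $\widetilde E\otimes A$ on $C$. By semicontinuity,
\begin{equation}\label{eq61}
h^1(E_\beta\otimes A)\le h^1(\widetilde E\otimes A)
\end{equation}
for all but finitely many $\beta$.

Apply this first in the tangent case, for which $z$ is also admissible, with $A=\cO(-D)$ and $D$ effective of degree $\delta$. Since $\widetilde E\supset f^*T_X$, the right hand side of \eqref{eq61} is zero. The divisors $D$ form a complete variety, so $f_\beta$ is $\delta$-free for general $\beta$.

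Now return to the given case and take $A=K\otimes M^{-1}$. By Serre duality, $h^0(E_\beta^*\otimes M)\le h^0(\widetilde E^*\otimes M)$. We claim that
\begin{equation}\label{eq62}
H^0(\widetilde E^*\otimes M)\subset\ker J_{M,z}.
\end{equation}
Given this, we choose for each $k$ a line bundle $M$ of degree $k$ minimising $\dim\ker J_{M,z}$, and take $f^+=f_\beta$ with $\beta$ outside a countable set.

If $i=1$, then $\widetilde E=E_1$. This sheaf contains $\tau^{-1}v$, where $v$ is a local section of $E$ whose value at $t_0$ is the direction of $l$. So sections of $\widetilde E^*\otimes M$ vanish at $z$, which is \eqref{eq62}.

Suppose that $i\ge2$. Let $t\mapsto(t,l_t)$ be any local analytic section of $Z\to C$ through $z$. Let $v(t)$ be a local generator of the tangent line to $l_t$ at $f(t)$, regarded as a section of $E$. The lines $l_t$ form a ruled surface $S$ over a disc, with a section $\Sigma$ given by the points $f(t)$, and $S$ maps naturally to $W$. The derivative of the family at $t_0$ is a section of $N_{l/W}$ whose value at $p$ is the vector $w$ of Lemma \ref{l61}. Its component in the trivial quotient of $N_{l/W}$ is therefore a non-zero constant. Hence $S\to W$ is an immersion along $l$, and near $l$ the bundle
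\[N_{(\Sigma\cup l)/S}=\cO_S(\Sigma+l)|_{\Sigma\cup l}\]
is a line subbundle of $N_{Y/W}$. On $l$ it has degree $1$, so it lies in $\cO(1)^{i-1}$. On $\Sigma$ it is generated by $\tau^{-1}v(t)$. Thus the value of $\tau^{-1}v(t)$ at $t_0$ lies in $\Lambda$, that is, $\tau^{-2}v(t)\in\widetilde E$.

It follows that every $\phi\in H^0(\widetilde E^*\otimes M)$ has $\phi(v(t))$ divisible by $\tau^2$. In other words, $\phi|_Z$ vanishes to order $2$ along every local section of $Z\to C$ through $z$. Since $Z\to C$ is smooth at $z$, the tangent vectors of these sections span $T_zZ$. This proves \eqref{eq62}.
\end{proof}

We can now carry out the inductive step.

\begin{prop}\label{p63}
Let $f:C\to X$ be $\delta$-free of degree $e>0$, and let $E$ be $f^*T_X$ or, if $f$ is an immersion, $N_f$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\mu(E)+g<e$;
\item[(b)] $i>r$;
\item[(c)] $i=r$ and $r$ does not divide $\deg E$.
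\end{itemize}
Then there is a $\delta$-free morphism $f^+:C\to X$ of degree $e+1$, an immersion in the normal case, such that $u(E^+)\le(u(E)-1)_+$. In particular, $E^+$ is balanced if $E$ is.
\end{prop}
\begin{proof}
Replacing $f$ by a very general deformation does not increase any $h_E(k)$. So, by Lemmas \ref{l21}(i) and \ref{l52}, we can suppose that $f$ is good. Let $\mathbf a$ be the type of $E$ and write $\rho=\rho_E$. By \eqref{eq22} and \eqref{eq23}, each of (a), (b) and (c) implies that
\begin{equation}\label{eq63}
a_1<e\quad\mbox{or}\quad\rho(a_1)<i.
\end{equation}
Note that, if $i=1$, the first alternative holds.

We begin by choosing a component of $Z$. Take $M$ of degree $a_1$ with $h^0(E^*\otimes M)=h_E(a_1)>0$, and a non-zero section of $E^*\otimes M$. It does not vanish identically on some component $Z'$ of $Z$, which dominates $C$ if $i\ge2$. This follows from Proposition \ref{p54}(i) for $i\ge2$ and from Proposition \ref{p55} for $i=1$. The spaces $H^0(E^*\otimes M)$ of minimal dimension form a vector bundle over an open subset of $\Pic^{a_1}C$. So the following statement holds for $k=a_1$:
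\begin{equation}\label{eq64}
\mbox{for general }(M,z)\in\Pic^kC\times Z',\ z\mbox{ is not a base point of }H^0(E^*\otimes M).
\end{equation}
Twisting $M$ by general points shows that \eqref{eq64} holds for all $k\ge a_1$. A general $z\in Z'$ is admissible: for $i\ge2$, apply Proposition \ref{p54}(i) to $L=E_t^*$, which has dimension $r\ge i-1$.

Put $\epsilon(k)=1$ if $k>a_1$ or $\rho(k)\ge i$, and $\epsilon(k)=0$ otherwise. We claim that, for general $(M,z)\in\Pic^kC\times Z'$,
\begin{equation}\label{eq65}
\rk J_{M,z}\ge\min\{\rho(k),i-1\}+\epsilon(k).
\end{equation}
For $k<a_1$ there is nothing to prove, and for $i=1$ the claim is \eqref{eq64}. So let $i\ge2$ and $k\ge a_1$, and put $t=\pi(z)$. The image of $H^0(E^*\otimes M)$ in the fibre at $t$ has dimension $\rho(k)$. By \eqref{eq64} and Proposition \ref{p54}(i), the composite of $J_{M,z}$ with restriction to $Z_t$ has rank $\min\{\rho(k),i-1\}$. It remains to gain one more condition when $\epsilon(k)=1$.

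Suppose first that $k>a_1$. The pair $(M(-t),z)$ is general in $\Pic^{k-1}C\times Z'$, so some section $\phi$ of $E^*\otimes M(-t)$ is non-zero at $z$. As a section of $E^*\otimes M$, it vanishes on $Z_t$, and it has non-zero differential at $z$ because $Z\to C$ is smooth there. So $J_{M,z}(\phi)$ is non-zero and restricts to zero on $Z_t$, as required.

Suppose next that $k=a_1$ and $\rho(k)\ge i$. Then $k<e$ by \eqref{eq63}. Since $h_E(k-1)=0$, the space $H^0(E^*\otimes M)$ injects into a general fibre, and it has dimension $\rho(k)\ge i$. By Proposition \ref{p54}(ii), $J_{M,z}$ has rank $i$. This proves \eqref{eq65}.

Now let $\mathbf b$ be obtained from $\mathbf a$ by adding $1$ to $a_1,\dots,a_{i-1}$ and then adding $1$ to a smallest entry of the result. The first operation lowers $h_{\mathbf a}(k)$ by $\min\{\rho(k),i-1\}$ and the second lowers it by $\epsilon(k)$. Apply Proposition \ref{p62} with $z$ very general in $Z'$. By \eqref{eq65}, we obtain $h_{E^+}\le h_{\mathbf b}$. Since $\deg E^+=\deg E+i$, the type of $E^+$ has the same sum as $\mathbf b$. Lemma \ref{l21} therefore gives
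\[u(E^+)\le u(\mathbf b)\le(u(E)-1)_+.\qedhere\]
\end{proof}

\section{Existence in genus zero}\label{zero}

\begin{proof}[Proof of Theorem \ref{t1}]
By Lemma \ref{l25} and \eqref{eq24}, there is a free immersion with balanced normal bundle, of degree $1$ if $i\ge2$ and of degree $2$ if $i=1$. For $E=N_f$ with $f$ of degree $e$, we have $r=m-1$ and
\[\mu(E)=\frac{ei-2}{m-1}.\]
So hypothesis (a) of Proposition \ref{p63} holds if $i\le m-1$, and (b) holds if $i=m$. By induction we obtain free immersions with balanced normal bundle in all degrees, except for $e=i=1$.

In that case, let $f$ be a good conic with trivial normal bundle. Then $f^*\Omega_X$ has a non-zero section, so $Z\ne\emptyset$ by Proposition \ref{p55}. By Lemma \ref{l61}, $X$ contains a line with normal bundle $\cO^{m-2}\oplus\cO(-1)$, which is balanced.

An immersion of degree $\le2$ is an embedding. In the remaining cases with $(i,e)\ne(1,3)$, we have $ei\ge4$. Then $N_f$ has at least two summands of positive degree, and $f^*T_X$ has at least three. For distinct $t,t'\in\PP^1$, the sections of $f^*T_X$ vanishing at $t$ therefore span a space of dimension $\ge3$ at $t'$. So the condition $f(t)=f(t')$ has codimension $\ge3$ in the space of deformations of $f$. As $(t,t')$ depends on two parameters, a general deformation is an embedding.
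\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Necessity is in Proposition \ref{p41}. Let $e_0$ be the least integer with $e_0i\ge m+1$, and let $f$ be an immersion of degree $e_0$ with $N_f$ balanced. Since $i\le m-1$, we have $m-1\le\deg N_f\le2m-3$, so the summands of $N_f$ have degree $1$ or $2$. The sequence
\[0\lra\cO(2)\lra f^*T_X\lra N_f\lra0\]
therefore splits. So $f^*T_X$ is balanced and $f$ is free. In every degree $e$ we have $\mu(f^*T_X)=ei/m<e$, and the result follows by induction from Proposition \ref{p63}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
In view of Proposition \ref{p41}, only sufficiency remains. For (a), take $f$ as in Theorem \ref{t1}. All summands of $N_f$ have degree $\ge q-1$, so $f$ is free and $H^0(f^*T_X)$ maps onto the sum of any $q$ fibres of $N_f$ at distinct points. Hence the evaluation map $H\times(\PP^1)^q\to X^q$ has surjective differential at some point, and is dominant on the corresponding component. For (b), we have $ei\ge2m$, so Theorem \ref{t2} gives $f$ with $f^*T_X$ balanced. All its summands have degree $\ge q-1$, so evaluation at $t_1,\dots,t_q$ is smooth at $f$.
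\end{proof}

\begin{ex}\label{ex1}
A general quintic hypersurface in $\PP^6$ has $m=5$ and $i=2$. For every $q\ge1$, it contains a smooth rational curve of degree $2q-1$ with normal bundle $\cO(q-1)^4$ through $q$ general points. No irreducible rational curve of smaller degree passes through them.
\end{ex}

\begin{rem}\label{r2}
On a quadric, a balanced $f^*T_X$ is $\cO(e)^m$, so \eqref{eq63} fails with $a_1=e$. By Theorem \ref{t28}, the conclusion of Proposition \ref{p63} fails as well. The bound $k<e$ in Proposition \ref{p54}(ii) therefore cannot be weakened in general.
\end{rem}

\section{Existence in higher genus}\label{higher}

Proposition \ref{p63} does not require the initial curve to be balanced, and this is what makes the passage to higher genus possible.

\begin{proof}[Proof of Theorem \ref{t3}]
We first check the hypotheses of Proposition \ref{p63}. For $E=N_f$, hypothesis (a) reads
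\[e(m-1-i)>(m+1)g-2,\]
which holds for large $e$ if $i\le m-2$. If $i=m$, then (b) holds. If $i=m-1$, then $\deg N_f\equiv2g-2\bmod(m-1)$, so (c) holds by assumption. For $E=f^*T_X$, hypothesis (a) reads $e(m-i)>mg$, which holds for large $e$ because $X$ is not a quadric. So in each case there is an $e_1$ such that the proposition applies in all degrees $e\ge e_1$.

By Theorem \ref{t1}, there is a morphism $\PP^1\to X$ along which all summands of $T_X$ have positive degree. Compose it with a morphism $C\to\PP^1$ of degree at least $\max\{2g+1,e_1\}$. The composite is $2$-free and has degree $e_2\ge e_1$. By Proposition \ref{p22}(ii), it deforms to a $2$-free embedding $f$. Let $E$ be $N_f$ or $f^*T_X$, as appropriate.

Now apply Proposition \ref{p63} repeatedly. After $u(E)$ steps the bundle is balanced, and it remains balanced at every later step. So, for every $e\ge e_2+u(E)$, we obtain a $2$-free morphism of degree $e$, an immersion in the normal case, whose bundle is balanced. A general deformation of it is an embedding with the same property.
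\end{proof}

\end{document}
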